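\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\bc}{\mathbf c}
\newcommand{\tn}{\mathsf t}
\newcommand{\sh}{\mathsf s}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
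\DeclareMathOperator{\spn}{span}

\title[BHE threefolds of cohomogeneity at most two]{Compact Bismut Hermitian-Einstein threefolds\\ of cohomogeneity at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C55, 53C25, 53E30}
\keywords{Bismut Hermitian-Einstein metrics; pluriclosed flow; torus actions; cohomogeneity one.}

\begin{document}

\begin{abstract}
We classify the compact non-K\"ahler Bismut Hermitian-Einstein threefolds which are not Bismut-flat and whose group of holomorphic isometries has dimension at least four. They form two families. The first has $T^4$-symmetry. Here existence is equivalent to a convexity condition on a null polygon in $\R^{2,4}$, and the solutions are parametrized by an explicit polyhedral cone. The second consists of new cohomogeneity one structures on $S^3\times S^3$ with symmetry algebra $\R^2\oplus\su(2)$, and their finite quotients. As an application, we obtain solutions on $(k-1)(S^2\times S^4)\#k(S^3\times S^3)$ for every $k\geq1$, and we determine the values of $k$ for which regular solutions exist.
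\end{abstract}

\maketitle

\section{Introduction}
A Hermitian manifold $(M,g,J)$, with $\omega=g(J\cdot,\cdot)$, is \emph{Bismut Hermitian-Einstein} (BHE) if
\[
dd^c\omega=0,\qquad \rho^B=0,
\]
where $\rho^B$ is the Ricci form of the Bismut connection $\nabla^B$. If $M$ is compact and $\cH=-d^c\omega$, there is a function $f$, unique up to a constant, such that
\begin{equation}\label{GRS}
\mathrm{Ric}_g-\tfrac14\cH^2+\nabla^2f=0,\qquad \delta\cH+\imath_{\nabla f}\cH=0.
\end{equation}
Let $\vartheta$ be the Lee form. The \emph{canonical fields} $V_1=\vartheta^\sharp-\nabla f$ and $V_2=JV_1$ are holomorphic, Killing and $\nabla^B$-parallel, and they vanish only when $g$ is K\"ahler \cite{GFJS,ABLS}. We call $g$ \emph{normalized} if $|V_1|=1$; every non-K\"ahler solution can be rescaled in this way. The identity component $G$ of the group of holomorphic isometries preserves $f,V_1,V_2$, so its center has dimension at least two. The structure is \emph{regular} if $V_1,V_2$ generate a free $T^2$-action.

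In complex dimension three, Apostolov, Barbaro, Lee and Streets \cite{ABLS} reduced the equations to a sixth order equation for a transverse K\"ahler metric. The Bismut-flat solutions are classified in \cite{WYZ}. Apostolov, Lahdili and Lee \cite{ALL} found Futaki and Matsushima type obstructions, as well as explicit non-flat solutions on $S^3\times S^3$ and $S^1\times S^2\times S^3$; for related supergravity backgrounds see \cite{DGS}. With Rochon \cite{ALLR}, they obtained regular solutions on three further manifolds by gluing. Podest\`a and Raffero \cite{PR} proved that a non-flat solution of cohomogeneity one has $\mathfrak g\cong\R^3\oplus\su(2)$ or $\mathfrak g\cong\R^2\oplus\su(2)$. Their Main Theorem classifies the first case, and they leave the second one open.

We extend their classification to all non-flat solutions with $\dim G\ge4$, and thus to all those of cohomogeneity at most two. The statement requires some linear algebra.

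A \emph{toric datum} $\cD$ consists of a four-dimensional torus $\T=\mathfrak t/2\pi\Gamma$, a basis $V_1,V_2$ of a plane $\mathfrak v\subset\mathfrak t$, and vectors $v_a\in\Gamma$, $a\in\Z/N\Z$, subject to two conditions. Each pair $v_a,v_{a+1}$ is part of a basis of $\Gamma$, and the images $\nu_a$ of the $v_a$ in $E=\mathfrak t/\mathfrak v$ span, in cyclic order, the rays of a complete fan. Such a datum defines a compact complex threefold $M_\cD$ with a $\T$-action, see Section \ref{sub:lift}.

We identify $\mathfrak v$ with $\R^2$ by means of $V_1,V_2$, choose a splitting $\mathfrak t=E\oplus\R^2$, and write $v_a=(\nu_a,p_a)$. The space
\[
W=E\oplus E^*\oplus\R^2,\qquad \ip{Z,Z}=2x(y)-|\psi|^2\quad\text{for }Z=(y,x,\psi),
\]
has signature $(2,4)$. A \emph{null lift} of $\cD$ is a family of vectors $n_a=(\nu_a,\mu_a,p_a)\in W$ with
\[
\ip{n_a,n_a}=\ip{n_a,n_{a+1}}=0\qquad\text{for all }a.
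\]
It exists exactly when one quadratic equation holds, and is then unique up to isometry (Lemma \ref{lem:lift}). We call $\cD$ \emph{stable} if it has a null lift and there is a vector $w=(0,\gamma,(0,-1))\in W$ such that
\begin{equation}\label{stable}
\ip{w,n_a}=-1\quad\text{for all }a,\qquad w=\sum_a m_an_a\quad\text{with all }m_a>0.
\end{equation}
In this case $W$ acts by $\lambda_a\mapsto\lambda_a+\ip{Z,n_a}$ on the non-empty open convex cone
\[
\cK=\{\lambda\in\R^N:\ \lambda_{a-1}+\lambda_{a+1}>2\lambda_a\ \text{ whenever }\ v_{a-1}+v_{a+1}=2v_a\}.
\]

\begin{MainTheorem}\leavevmode
\begin{enumerate}[$(1)$]
\item The threefold $M_\cD$ admits a $\T$-invariant normalized BHE metric with canonical fields $V_1,V_2$ if and only if $\cD$ is stable. In that case these metrics, modulo the action of $\T^\C$, are in bijection with $\cK/W$, a cone of dimension $N-\rk(n_1,\dots,n_N)\geq N-6$.
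\item For every integer $k\ge2$ and every real number $b$ with
\begin{equation}\label{range}
b^2<\frac{k+1}{k^2(k-1)}
\end{equation}
there is a normalized, non-Bismut-flat BHE structure $(g_{k,b},J_{k,b})$ of cohomogeneity one on $S^3\times S^3$ with $\mathfrak g\cong\R^2\oplus\su(2)$. These structures are pairwise non-isomorphic.
\item Every compact connected normalized BHE threefold which is not Bismut-flat and has $\dim G\ge4$ is either as in $(1)$, or the quotient of a structure in $(2)$ by a finite, freely acting subgroup of the central torus $T^2$.
\end{enumerate}
\end{MainTheorem}

The compact examples of \cite{PR} and \cite{ALL} belong to the case $N=4$ of part (1). Parts (2) and (3) show that the second algebra of \cite{PR} does occur, and complete the classification in cohomogeneity one. The only groups we do not treat are $G=T^2$ and $G=T^3$. A new family of complete non-compact examples is described in Remark \ref{rem:noncompact}.

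Let $M_k=(k-1)(S^2\times S^4)\#k(S^3\times S^3)$. Grantcharov, Grantcharov and Poon \cite{GGP} asked whether these manifolds carry BHE structures. For regular structures one must have $k\le8$, by a result of Streets quoted in \cite{ALLR}. Regular structures for $k=4,6$ are given in \cite[Theorem 3]{ALLR}, where the cases $k=2,3,5,7$ are posed as an open problem. We answer both questions.

\begin{TheoremA}
For every $k\ge1$, the manifolds $M_k$ and $S^1\times\#k(S^2\times S^3)$ carry non-K\"ahler BHE structures. The manifold $M_k$ carries a regular one if and only if $k\in\{1,3,4,5,6,7,8\}$.
\end{TheoremA}

In particular, compact simply connected non-K\"ahler BHE threefolds have infinitely many homotopy types.

To prove part (1), we do not use the sixth order equation. We encode a toric pluriclosed metric by a spacelike surface in $W$. Pluriclosed flow then becomes mean curvature flow, and BHE metrics become translating solitons with velocity $w$. Condition \eqref{stable} makes the ambient quadratic form a barrier, and this leads to uniform estimates.

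Several ingredients come from earlier work. Spacelike graphs are a familiar model for the real Monge-Amp\`ere equation \cite{Hi}, and their mean curvature flow is studied in \cite{LL}. We use Ishida's classification of maximal torus actions \cite{Is} and the regularity theory for pluriclosed flow of \cite{JS,GFJS}. Uniqueness rests on a two-point maximum principle of the kind used for maximal surfaces in \cite{CTT}. The result itself is an analogue of the Wang-Zhu theorem \cite{WZ} on toric Fano manifolds.

Section \ref{sec:sym} reduces the classification to two cases, which are treated in Sections \ref{sec:toric} and \ref{sec:su2}. Theorem A is proved in Section \ref{sec:ex}.

\smallskip
\noindent{\bf Notation.} We write $\hat\xi$ for the vector field induced by $\xi\in\mathfrak g$. On $1$-forms $J\alpha=-\alpha\circ J$, and $d^c=Jd$ on functions, so that $dd^c=2i\partial\bar\partial$.

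\section{Symmetries of compact BHE threefolds}\label{sec:sym}
Consider a Hermitian threefold with holomorphic Killing fields $V_1$ and $V_2=JV_1$ of unit length, spanning a foliation $\cV$. Put $\eta_i=V_i^\flat$, and assume that the basic forms $F_i=d\eta_i$ have type $(1,1)$. Write $\omega=\eta_1\wedge\eta_2+\omega^T$. Let $\Lambda$ be the trace with respect to $\omega^T$, with $\Lambda\omega^T=2$, and let $\vartheta^T$ and $\rho^T$ be the Lee form and the Chern-Ricci form of $\omega^T$. Differentiating $\omega$, and using $\rho^B=\rho^C+dJ\vartheta$, gives (cf.\ \cite[Section 2]{ABLS})
\begin{equation}\label{formulas}
\begin{gathered}
dd^c\omega=dd^c\omega^T-F_1^2-F_2^2,\qquad \vartheta=\vartheta^T+(\Lambda F_1)\eta_2-(\Lambda F_2)\eta_1,\\
\rho^B=\rho^T+d\Big(J\vartheta^T-\sum_i(\Lambda F_i)\eta_i\Big).
\end{gathered}
\end{equation}
By \cite[Section 2]{ABLS}, this applies to the canonical fields of a compact normalized BHE threefold. There $\vartheta=df+\eta_1$ with $f$ basic. Hence $\omega_K=e^{-f}\omega^T$ is transversally K\"ahler and, if $\rho_K$ is its Ricci form,
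\begin{equation}\label{reduced}
\Lambda F_1=0,\qquad \Lambda F_2=-1,\qquad F_2=-\rho_K,\qquad dd^c\omega^T=F_1^2+F_2^2.
\end{equation}
Conversely, if $e^{-f}\omega^T$ is closed for some basic $f$ and \eqref{reduced} holds, then the metric is BHE with $\vartheta=df+\eta_1$. In the compact case $V_1,V_2$ are then its canonical fields, because a gradient Killing field vanishes.

For the rest of this section, $M$ is a compact connected normalized BHE threefold which is not Bismut-flat. Part (a) of the next lemma is the Bochner argument of \cite{PR}. Part (b) is a geometric form of the splitting of conserved currents into chiral parts, familiar from conformal field theory.

\begin{lemma}\label{lem:bochner}
{\rm(a)} Every closed $1$-form vanishing on $\cV$ is exact.

{\rm(b)} If $A,B$ lie in the semisimple part of $\mathfrak g$, then $g(\hat A,\hat B)$ is constant.
\end{lemma}
\begin{proof}
The restricted holonomy of $\nabla^B$ is a non-trivial subgroup of $\SU(3)$, so it cannot fix a complex $2$-plane pointwise. Hence every $\nabla^B$-parallel $1$-form lies in $\spn(\eta_1,\eta_2)$.

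Put $\delta_f=\delta+\imath_{\nabla f}$ and $\nabla^\pm\alpha=\nabla\alpha\mp\frac12\imath_{\alpha^\sharp}\cH$, so that $\nabla^+=\nabla^B$. Integrating against $e^{-f}\mathrm{vol}_g$, define bilinear forms on $1$-forms by
\[
D(\alpha,\alpha')=\int(d\alpha,d\alpha'),\qquad Q(\alpha,\alpha')=\int(\alpha'\wedge d\alpha,\cH).
\]
The form $Q$ is symmetric because $\delta_f\cH=0$. The weighted Bochner formula and \eqref{GRS} give
\begin{equation}\label{bochner}
\int\|\nabla^\pm\alpha\|^2=D(\alpha,\alpha)\mp Q(\alpha,\alpha)\qquad\text{if }\delta_f\alpha=0.
\end{equation}

(a) The form $\alpha$ is invariant under $V_1,V_2$, so there is a basic function $u$ with $\delta_f(\alpha+du)=0$. By \eqref{bochner}, $\alpha+du$ is $\nabla^B$-parallel. It vanishes on $\cV$, so it is zero.

(b) Since $A$ is a sum of commutators and $\cH$ is closed and invariant, $\imath_{\hat A}\cH=d\beta$ for a unique $\beta$ in the image of $\delta_f$. The form $\alpha=\hat A^\flat$ satisfies $\delta_f\alpha=0$ and $\delta_fd\alpha=2(\mathrm{Ric}_g+\nabla^2f)(\hat A,\cdot)$. Therefore $D(\alpha,\cdot)=Q(\beta,\cdot)$ and $D(\beta,\cdot)=Q(\alpha,\cdot)$, and \eqref{bochner} yields $\nabla^\pm(\alpha\pm\beta)=0$. The map $A\mapsto\alpha+\beta$ is equivariant with values in the trivial module $\spn(\eta_1,\eta_2)$, so it vanishes. Thus $\hat A$ is parallel for the metric connection $\nabla^-$.
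\end{proof}

\begin{proposition}\label{prop:dichotomy}
If $\dim G\ge4$, then either $\mathfrak g\cong\R^2\oplus\su(2)$, or a maximal torus $\T\subset G$ has dimension four and has a point with two-dimensional isotropy.
\end{proposition}
\begin{proof}
The algebra $\mathfrak t$ contains $\mathfrak v=\spn(V_1,V_2)$. By Lemma \ref{lem:bochner}(a), for $\xi\in\mathfrak t$ we have $\imath_{\hat\xi}\omega_K=du_\xi$ with $u_\xi$ invariant under $\T$. So the orbits are $\omega_K$-isotropic and $\dim\T\le4$. If $\dim\T\le3$, then $\mathfrak g$ is non-abelian with center containing $\mathfrak v$, which is the first case.

If $\dim\T=4$, choose $\xi$ so that $\xi+\mathfrak v$ meets no rational line of $\mathfrak t$. At a critical point of $u_\xi$, the isotropy algebra is a rational subspace which meets $\xi+\mathfrak v$ and intersects $\mathfrak v$ trivially. It therefore has dimension two.
\end{proof}

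\section{The case $\rk\mathfrak g=4$}\label{sec:toric}

\subsection{The complex manifold and its null lifts}\label{sub:lift}
Given a toric datum $\cD$, let $\mathcal X$ be the smooth toric fourfold whose maximal cones are spanned by the pairs $v_a,v_{a+1}$. Then
\[
M_\cD=\mathcal X/\exp\big(\C(V_2-iV_1)\big)
\]
is a compact complex threefold on which $JV_1=V_2$. By Ishida's theorem \cite{Is}, every compact connected complex threefold with an effective holomorphic $T^4$-action having a point with two-dimensional isotropy is equivariantly biholomorphic to such a quotient. The line by which one divides is the kernel of the action of $\mathfrak t^\C$. In the second case of Proposition \ref{prop:dichotomy}, we thus have $M=M_\cD$ with $V_1,V_2$ the canonical fields.

For each $a$ there is a covering map from $\C^2\times\C$ onto an invariant open set, which we call the $a$-th chart. In its coordinates $(z_1,z_2,\zeta)$, the vectors $v_a,v_{a+1}$ rotate $z_1,z_2$, and $V_1,V_2$ are the real and imaginary translations of $\zeta$. The quotient of the open $\T^\C$-orbit by $\T$ is $E$. In the $a$-th chart the quotient map is
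\[
y=y^1\nu_a+y^2\nu_{a+1},\qquad s_j:=|z_j|^2=e^{-2y^j}.
\]
Thus $M_\cD/\T$ is a polygon with interior $E$, whose $a$-th edge is $s_1=0$ in this chart. Smooth invariant functions are the functions which are smooth in $(s_1,s_2)\in[0,\infty)^2$ in each chart. For a symmetric tensor $h$ on $E$, the form $h_{jk}dy^j\wedge d^cy^k$ is smooth exactly when $h_{jj}/s_j$ and $h_{12}/(s_1s_2)$ are smooth.

The $a$-th \emph{sector} is the cone spanned by $\nu_a,\nu_{a+1}$. Let $\tau_a\geq0$ be the function on $E$ which is linear on each sector and has $\tau_a(\nu_b)=\delta_{ab}$. Let $\Pi_a:E\to\R^2$ be the linear map which agrees with $\sum\tau_bp_b$ on the $a$-th sector. Fixing an area form on $E$, we have $\Pi_a-\Pi_{a-1}=\det(\nu_a,\cdot)\,q_a$ for some $q_a\in\R^2$.

We write $Z^2=\ip{Z,Z}$, and $\|Z\|$ for a Euclidean norm on $W$. On $W_0=\{y=0\}$ we have $Z^2=-|\psi|^2\le0$, with equality exactly on $E^*$. A change of splitting $\psi\mapsto\psi-\Pi y$ is covered by the isometry
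\begin{equation}\label{split}
(y,x,\psi)\mapsto(y,\ x-\Pi^*\psi+\tfrac12\Pi^*\Pi y,\ \psi-\Pi y),
\end{equation}
so nothing depends on the splitting.

\begin{lemma}\label{lem:lift}
{\rm(a)} A null lift exists if and only if $\sum_ap_a\cdot q_a=0$. It is unique up to the isometries $x\mapsto x+B\det(y,\cdot)$, $B\in\R$.

{\rm(b)} If $\cD$ is stable, then $q_a=0$ if and only if $v_{a-1}+v_{a+1}=2v_a$. In that case $n_{a-1}+n_{a+1}=2n_a$.
\end{lemma}
\begin{proof}
(a) A null lift amounts to a continuous map $x:E\to E^*$ of the form $\frac12\Pi_a^*\Pi_ay+B_a\det(y,\cdot)$ on the $a$-th sector. Continuity at $\nu_a$ reads $B_a-B_{a-1}=-\frac12p_a\cdot q_a$.

(b) If $q_a=0$, the pairs $v_{a-1},v_a$ and $v_a,v_{a+1}$ are bases of the same lattice, so $v_{a-1}+v_{a+1}$ is a multiple of $v_a$. The functional $\ip{w,\cdot}$ descends to $\mathfrak t=W/E^*$ and shows that the multiple is $2$. The converse is clear. Now $Z=n_{a-1}+n_{a+1}-2n_a$ lies in $E^*$, so $0=Z^2=2\ip{n_{a-1},n_{a+1}}$. Hence $Z$ is orthogonal to $n_a$ and $n_{a+1}$, which forces $Z=0$.
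\end{proof}

Given a null lift, we put $\bc(y)=\sum_a\tau_a(y)n_a$. This is a null vector for every $y$.

\subsection{Pluriclosed metrics and spacelike surfaces}
Fix a null lift. For $\lambda\in\R^N$ put $\ell_a(Z)=\lambda_a-\ip{Z,n_a}$. For a graph $X(y)=(y,x(y),\psi(y))$ over $E$, write $X_j=\partial X/\partial y^j$ and
\[
h_{jk}=\ip{X_j,X_k}=\partial_jx_k+\partial_kx_j-\partial_j\psi\cdot\partial_k\psi .
\]
We call $X$ an \emph{admissible surface of class $\lambda$} if the following hold in each chart:
\begin{enumerate}[(i)]
\item $X=y^1n_a+y^2n_{a+1}+Y(s_1,s_2)$, with $Y:[0,\infty)^2\to W_0$ smooth;
\item $\ell_a(X)=0$ on $s_1=0$, and $\ell_{a+1}(X)=0$ on $s_2=0$;
\item $\omega^T=h_{jk}dy^j\wedge d^cy^k$ extends to a positive form on $\C^2$.
\end{enumerate}
Since $\partial_j=-2s_j\partial_{s_j}$, conditions (i) and (ii) already imply that $\omega^T$ is smooth. They also imply that $X-\bc$ and the products $\tau_a\ell_a(X)$ are bounded on $E$.

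Let $\beta=\beta_1+i\beta_2$ be the $\T^\C$-invariant holomorphic $1$-form on the open orbit which restricts on $\mathfrak t$ to the projection onto $\R^2=\C$. It is closed, and equals $d\zeta+2i\partial(\Pi_ay)$ in the $a$-th chart. Regarding $\psi$ as complex-valued, define
\begin{equation}\label{omegaX}
\eta=\eta_1+i\eta_2=\beta-2i\partial\psi,\qquad \omega_X=\eta_1\wedge\eta_2+\omega^T .
\end{equation}
In the chart $\eta=d\zeta-2i\partial\tilde\psi$, where $\tilde\psi=\psi-\Pi_ay$ is smooth. So $\omega_X$ is a Hermitian metric on $M_\cD$, with $F_i=dd^c\psi_i$.

We call a Hermitian metric \emph{adapted} if it is $\T$-invariant and pluriclosed, and has $|V_1|=1$. We call it \emph{untwisted} if, in addition, the $\T$-orbits are $\omega^T$-isotropic. The BHE metrics in part (1) of the Main Theorem are untwisted. Indeed, $\omega_K(\hat\xi,\hat\xi')$ is constant, and it vanishes at $z_1=z_2=0$.

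\begin{proposition}\label{prop:dictionary}
For every adapted metric, $\eta$ has the form \eqref{omegaX}, with $\tilde\psi$ smooth in each chart. If an untwisted metric exists, then $\cD$ has a null lift. For a fixed null lift, $X\mapsto\omega_X$ is a bijection from admissible surfaces, modulo translations by $W_0$, onto untwisted metrics.
\end{proposition}
\begin{proof}
Let $\omega$ be adapted. Contracting $\partial\bar\partial\omega=0$ with $\partial_{\bar\zeta}$ gives $\bar\partial\partial\eta=0$. So $\partial\eta$ is a holomorphic $2$-form on $\C^2$ invariant under both rotations, and it vanishes. Therefore $\eta-d\zeta=-2i\partial\tilde\psi$ for a smooth function $\tilde\psi$, which we may average to make it invariant. This proves the first claim.

A real invariant transverse $(1,1)$-form with isotropic orbits is $h_{jk}dy^j\wedge d^cy^k$ with $h$ symmetric. Put $H_{jk}=h_{jk}+\partial_j\psi\cdot\partial_k\psi$. Since $F_i^2=-dd^c(d\psi_i\wedge d^c\psi_i)$, formula \eqref{formulas} shows that the metric is pluriclosed if and only if
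\begin{equation}\label{SV}
\partial_2^2H_{11}+\partial_1^2H_{22}=2\partial_1\partial_2H_{12}.
\end{equation}
This holds when $H_{jk}=\partial_jx_k+\partial_kx_j$, so $\omega_X$ is untwisted.

Conversely, take an untwisted metric and fix $a$. By \eqref{split} we may assume $\Pi_a=0$. Then $H_{jj}/s_j$ and $H_{12}/(s_1s_2)$ are smooth. Put $x_j=-\frac12\int_{y^j}^\infty H_{jj}\,dy^j$, which is $s_j$ times a smooth function. The function $H_{12}-\partial_1x_2-\partial_2x_1$ is divisible by $s_1s_2$, and by \eqref{SV} it is killed by $\partial_1\partial_2$. So it is zero. We obtain a graph which induces $h$ and satisfies (i) and (ii) in this chart, for two lifts of $v_a,v_{a+1}$ spanning a null plane.

Two solutions of $\partial_jx_k+\partial_kx_j=H_{jk}$ differ by $B\det(y,\cdot)+x_0$, that is, by an affine isometry of $W$. Hence a single graph $X$ has this form in all charts. Adjacent charts give the same $n_a=\lim_{r\to\infty}X(r\nu_a)/r$ and the same $\lambda_a$. So $(n_a)$ is a null lift and $X$ is admissible. Prescribing the null lift fixes $B$.
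\end{proof}

Translating a surface by $Z\in W$ changes its class to $\lambda_a+\ip{Z,n_a}$, and pulls its metric back by an element of $\T^\C$. All pull-backs by $\T^\C$ arise in this way. Moreover, $X_1-n_a\in W_0$ gives $2\ip{X_1,n_a}=h_{11}+|\partial_1\tilde\psi|^2$, so
\begin{equation}\label{ell}
\ell_a(X)=\frac12\int_{y^1}^\infty\big(h_{11}+|\partial_1\tilde\psi|^2\big)\,dy^1>0 .
\end{equation}
Thus $X$ lies in the polyhedron $P_\lambda=\{Z:\ell_a(Z)\ge0\text{ for all }a\}$.

\subsection{The Bismut Ricci form}
On invariant functions, the Chern Laplacian of $\omega_X$ is $L=\Lambda dd^c=h^{jk}\partial_j\partial_k$. The vector $LX$ lies in $W_0$, and its normal part is the mean curvature vector of the surface. We have $\rho^T=-\frac12dd^c\log\det h$ and $\vartheta^T_l=h^{jk}(\partial_lh_{jk}-\partial_kh_{jl})$. Consequently
\begin{equation}\label{tangential}
\ip{LX,dX}=h^{jk}\big(\partial_kh_{jl}-\tfrac12\partial_lh_{jk}\big)dy^l=\tfrac12d\log\det h-\vartheta^T .
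\end{equation}
By \eqref{formulas}, $-\rho^B=d\big(\ip{LX,d^cX}+\sum_i(L\psi_i)\eta_i\big)$. Substituting \eqref{omegaX}, we obtain
\begin{equation}\label{rhoB}
-\rho^B=d(Lx_k)\wedge d^cy^k+d(L\psi_1)\wedge(\beta_1+d\psi_2)+d(L\psi_2)\wedge(\beta_2-d\psi_1).
\end{equation}

\begin{proposition}\label{prop:translator}
The metric $\omega_X$ is BHE with canonical fields $V_1,V_2$ if and only if $LX=w$ for a constant vector $w=(0,\gamma,(0,-1))$. In that case $\ip{w,n_a}=-1$ for all $a$.
\end{proposition}
\begin{proof}
The forms $d^cy^1,d^cy^2,\beta_1,\beta_2$ restrict to a coframe on each principal orbit. So \eqref{rhoB} vanishes exactly when $LX$ is a constant $w\in W_0$. Then \eqref{tangential} gives $\vartheta^T=df$, where
\begin{equation}\label{f}
f=\tfrac12\log\det h-\ip{w,X}.
\end{equation}
In each chart $\vartheta^T$ and $\frac12\log\det h+y^1+y^2$ are smooth. Hence $\ip{w,n_a}=-1$ and $f$ is smooth. By \eqref{formulas}, the canonical fields are $V_1,V_2$ exactly when $L\psi=(0,-1)$.
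\end{proof}

For such a vector $w$ we have $w^2=-1$, and $\ip{w,X}=-\sum\tau_a+O(1)$ tends to $-\infty$ as $y\to\infty$. We call a continuous function $u$ on $E$ a \emph{subsolution} if $L\chi\ge0$ at every local maximum of $u-\chi$, for every smooth $\chi$.

\begin{lemma}\label{lem:liouville}
Suppose that $LX=w$ as above. Then every subsolution which is bounded above is constant, and $\cD$ is stable.
\end{lemma}
\begin{proof}
Let $B\subset E$ be a disc. On the complement of its preimage in $M_\cD$, solve $L\chi=2$ for the Chern Laplacian, with zero boundary values. The solution is bounded and invariant, and $L(\chi+\ip{w,X})=1$. For $\delta>0$, the function $u+\delta(\chi+\ip{w,X})$ therefore attains its maximum over $E\setminus B$ on $\partial B$. Letting $\delta\to0$ gives $\sup_Eu=\sup_Bu$. Since $B$ is arbitrary, $u$ is constant.

If $w$ is not in the relative interior of the cone spanned by the $n_a$, there is $\xi\in W$ with $\ip{\xi,n_a}\le0\le\ip{\xi,w}$ for all $a$, and at least one inequality is strict. Then $\ip{\xi,X}$ is a non-constant subsolution which is bounded above, a contradiction.
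\end{proof}

This proves that stability is necessary. For the rest of the section, $\cD$ is stable.

\subsection{The classes of admissible surfaces}
Every complete fan in a plane is the normal fan of a polygon. Choose such a polygon $\{x\in E^*:l_a(x)\ge0\}$, where $l_a(x)=\kappa_a-x(\nu_a)$, and let $o_a$ be the vertex $l_a=l_{a+1}=0$. Then $\kappa\in\cK$.

Let $\phi_0$ be the Legendre transform of Guillemin's potential $\frac12\sum l_a\log l_a$ \cite{Gu}. It satisfies $\phi_0(y)=\max_ao_a(y)+O(1)$, and the inverse of $d\phi_0$ is $y=-\frac12\sum(1+\log l_a)\nu_a$. In the $a$-th chart, $s_1/l_a$ and $s_2/l_{a+1}$ are therefore smooth and positive. As in the rational case, it follows that $d\phi_0$ extends to a diffeomorphism of $M_\cD/\T$ onto the polygon, and that $dd^c\phi_0$ is a smooth transverse K\"ahler form.

\begin{proposition}\label{prop:classes}
An admissible surface of class $\lambda$ exists if and only if $\lambda\in\cK$.
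\end{proposition}
\begin{proof}
If $v_{a-1}+v_{a+1}=2v_a$, then $\lambda_{a-1}+\lambda_{a+1}-2\lambda_a=(\ell_{a-1}+\ell_{a+1}-2\ell_a)(X)$ by Lemma \ref{lem:lift}. By \eqref{ell} and (iii), this is positive at an interior point of the $a$-th edge.

Conversely, let $\lambda\in\cK$. Choose $\epsilon>0$ with $\lambda'=\lambda-\epsilon\kappa\in\cK$, and put $\phi=\sum\lambda'_a\tau_a$. Let $\theta_r$ be the standard mollifier on $E$, positive exactly on the open ball of radius $r$. Consider the graph
\[
X'=\bc*\theta_r+d(\phi*\theta_{r/2}),
\]
where the second term takes values in $E^*$. In the $a$-th chart, with $y^2$ bounded below and $y^1$ large, $X'-y^1n_a$ is independent of $y^1$ and $\ip{X',n_a}=\lambda'_a$. The same holds with the indices exchanged. So $X'$ satisfies (i) and (ii) for $\lambda'$.

Let $\bc_a$ be the linear map which agrees with $\bc$ on the $a$-th sector, and let $\pi_a(y)$ be the mass of that sector for $\theta_r(y-\cdot)$. For $e\in E$, the vector $\bc_ae$ is null and $\bc_ae-\bc_be\in W_0$. Hence the metric induced by $X'$ is
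\[
h'(e,e)=\sum_{a<b}\pi_a\pi_b|\Pi_ae-\Pi_be|^2+2\,\partial_e^2(\phi*\theta_{r/2})
\ \ge\ \sum_a\big(\pi_{a-1}\pi_a|q_a|^2+j_a\,\delta_a*\theta_{r/2}\big)\det(\nu_a,e)^2 .
\]
Here $\delta_a$ is length measure on the ray through $\nu_a$, and the constant $j_a$ measures the jump of $d\phi$ across that ray. If $q_a=0$, then $j_a>0$ because $\lambda'\in\cK$. For the other rays, note that $\delta_a*\theta_{r/2}=O(1/r)$, while on its support $\pi_{a-1}\pi_a$ has a positive lower bound independent of $r$. Thus $h'\ge0$ for large $r$, and $X'+\epsilon\,d\phi_0$ is admissible of class $\lambda$.
\end{proof}

\subsection{The pluriclosed flow}
On a compact complex manifold, the pluriclosed flow $\dot\omega=-2(\rho^B)^{1,1}$ has a unique solution on a maximal interval $[0,T)$ for each pluriclosed initial metric $\omega_0$ \cite{ST}. The forms $\omega_t$ and $\mathfrak b_t=-2\int_0^t(\rho^B)^{2,0}$ determine pointwise a Hermitian metric $\mathbf G_t$ of constant determinant on $T^{1,0}\oplus(T^{1,0})^*$, called the generalized metric. Put $\Theta=\tr_{\mathbf G_t}\mathbf G_0\geq1$ and $\Box=L-\partial_t$, where $L$ is the Chern Laplacian of $\omega_t$. We use the following known result.

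\begin{theorem}[\cite{JS}, {\cite[Section 5]{GFJS}}]\label{thm:JS}
We have $\Box\log\Theta\ge-C\tr_{\omega_t}\omega_0$, with $C$ depending only on $\omega_0$. If $\Theta$ is bounded on $M\times[0,T)$, then $T=\infty$, and the metrics $\omega_t$ are uniformly equivalent to $\omega_0$ and bounded in every $C^k$ norm.
\end{theorem}

The inequality is the Schwarz lemma for the Hermitian-Yang-Mills type flow satisfied by $\mathbf G_t$; see \cite[Proposition 5.5]{GFJS} and \cite[Lemma 3.5]{JS}. The second statement follows from \cite[Theorem 1.2]{JS}.

\begin{lemma}\label{lem:flow}
If $\omega_0=\omega_{X^0}$ with $X^0$ admissible of class $\lambda$, then $\omega_t=\omega_{X^t}$ for admissible surfaces $X^t$ of class $\lambda$ which satisfy
\begin{equation}\label{flow}
\Box X=w .
\end{equation}
In each chart, the map $Y$ of {\rm(i)} is smooth in $(s_1,s_2,t)$.
\end{lemma}
\begin{proof}
The flow is $\T$-invariant by uniqueness. On the open orbit $\rho^B$ is the differential of an invariant $1$-form, so $\rho^B(V_1,V_2)=0$ and $\omega_t$ remains adapted. By Proposition \ref{prop:dictionary} and \eqref{formulas}, the flow of adapted metrics is the system
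\begin{equation}\label{system}
\dot\eta=-2i\partial(\Lambda F_1+i\Lambda F_2),\qquad \dot\omega^T=-2(\rho^T+dJ\vartheta^T)^{1,1}+2\sum_i(\Lambda F_i)F_i .
\end{equation}
Let $\iota$ be complex conjugation of $(z_1,z_2)$. It fixes $y$ and reverses $d^cy$, so its action on invariant basic forms is independent of the chart, and $-\iota^*F_i=F_i$. Hence $(\eta,\omega^T)\mapsto(\eta,-\iota^*\omega^T)$ preserves adapted solutions of \eqref{system}. Its fixed points are the untwisted metrics. By uniqueness, $\omega_t$ is untwisted.

For any admissible $X$ representing $\omega_t$, put $Z=LX-w\in W_0$ and define the smooth function $f$ by \eqref{f}. Then $Z$ is determined by $\omega_t$ through
\begin{equation}\label{Z}
\psi(Z)=(\Lambda F_1,\Lambda F_2+1),\qquad \ip{Z,dX}=df-\vartheta^T .
\end{equation}
The last form is smooth on $M_\cD$, so its $dy^j$-component is divisible by $s_j$. It follows that $Z$ is smooth in $(s_1,s_2,t)$, and that $\ip{Z,n_a}=0$ on the $a$-th edge. By \eqref{tangential}, the system \eqref{system} reads $d\dot\psi=d\psi(Z)$ and $\dot h_{jk}=\ip{\partial_jZ,X_k}+\ip{\partial_kZ,X_j}$. The right-hand side of the second equation involves $X$ only through $d\psi$. Therefore $X^t=X^0+\int_0^tZ$ has the required properties.
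\end{proof}

By \eqref{rhoB} and \eqref{flow}, on the open orbit we have
\begin{equation}\label{torsionpot}
-\rho^B=\partial_t\big(dx_k\wedge d^cy^k+d\psi_1\wedge\beta_1+d\psi_2\wedge\beta_2+d\psi_1\wedge d\psi_2\big).
\end{equation}
Thus $\Theta$ is a continuous function of $y$ and of the spacelike differential $dX^t(y)$ alone.

\subsection{A priori estimates and existence}
\begin{proposition}\label{prop:existence}
For every $\lambda\in\cK$ there is an admissible surface of class $\lambda$ with $LX=w$.
\end{proposition}
\begin{proof}
We run the flow from a surface $X^0$ given by Proposition \ref{prop:classes}. All constants below are independent of time. For a function $\Phi$ on $W$, equation \eqref{flow} gives
\[
\Box\Phi(X)=h^{jk}\Phi''(X_j,X_k)+\Phi'(w).
\]
In particular $\Box\ip{w,X}=-1$, $\Box\ell_a(X)=1$ and $\Box X^2=4+2\ip{w,X}$.

We shall use the following maximum principle. Suppose that $v$ is smooth on $E\times[0,T)$, is bounded above on each compact time interval, and satisfies $v\le K$ wherever $\Box v<1$. Then $v\le\max(K,\sup v|_{t=0})$. Indeed, for $0<\delta<1$ the function $v+\delta\ip{w,X}$ attains its maximum on each compact time interval. If this happens at $t>0$, then $\Box v\le\delta$ there. Since $\ip{w,X}$ is bounded above, we may let $\delta\to0$.

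\smallskip
\emph{Step 1: $-\ip{w,X}$ is uniformly proper.}
The space $U=\{n_1,\dots,n_N\}^\perp$ is negative definite. To see this, write $\xi\in U$ as $\bc(y)+\xi_0$ with $\xi_0\in W_0$. Then $\xi^2=\xi_0^2\le0$. If equality holds, $\xi_0$ lies in $E^*$ and is orthogonal to two consecutive $n_a$, so $\xi_0=0$. Then $0=\ip{\xi,w}=-\sum\tau_a(y)$, and $\xi=0$.

Consequently the $n_a$, together with a basis $(\xi_i)$ of $U$, span $W$. The functions $\ip{\xi_i,X}$ are smooth on $M_\cD$ and are killed by $\Box$, so they are uniformly bounded. By \eqref{stable}, $-\ip{w,X}=\sum m_a(\ell_a(X)-\lambda_a)$, where $m_a>0$ and $\ell_a(X)>0$. Hence, for some $c>0$,
\begin{equation}\label{proper}
-\ip{w,X}\ge c\|X\|-C .
\end{equation}

\emph{Step 2: the $C^0$ estimate.}
Fix $Z\in P_\lambda$ and put $v=-(X-Z)^2$. On compact time intervals $v=2\sum\tau_a(\ell_a(X)-\ell_a(Z))+O(1)$, which is bounded above. Moreover $\Box v=-4-2\ip{w,X-Z}$. By \eqref{proper}, $X$ is bounded wherever $\Box v<1$. The maximum principle gives
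\begin{equation}\label{upper}
-(X-Z)^2\le C(Z).
\end{equation}

Choose $\epsilon>0$ with $\lambda'=\lambda-\epsilon\kappa\in\cK$, and let $\ell'_a$ be the corresponding affine functions. The polyhedron $P_{\lambda'}$ contains an admissible surface, so $\ell'_a+\ell'_{a+1}$ has infimum zero on it. This infimum is attained at some $Z'_a\in P_{\lambda'}$. The points $Z_{ab}=Z'_a+\epsilon o_b$ lie in $P_\lambda$, and $\ell_a(Z_{aa})=\ell_{a+1}(Z_{aa})=0$.

Let $y$ lie in the $a$-th sector. Write $X(y)-Z_{aa}=\bc(\tilde y)+\xi_0$ with $\xi_0\in W_0$. The difference $\tilde y-y$ is a fixed vector, so $\tau_b(\tilde y)\le C$ for $b\ne a,a+1$. Therefore
\begin{equation}\label{lower}
-(X-Z_{aa})^2=|\psi(\xi_0)|^2+2\sum_b\tau_b(\tilde y)\big(\ell_b(X)-\ell_b(Z_{aa})\big)\ge|\psi(\xi_0)|^2-C .
\end{equation}
Together with \eqref{upper}, this shows that $u=\psi(X^t)-\psi(X^0)$ is uniformly bounded.

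\smallskip
\emph{Step 3: auxiliary functions.}
Define
\[
\varphi=\log\sum_ae^{2\ip{Z'_a,X}}+2\epsilon\phi_0(y)-X^2,\qquad \Psi=\sum_ae^{-\ell_a(X)}+\sum_i\ip{\xi_i,X}^2 .
\]
The function $\Psi$ is uniformly bounded. Since $\varphi=\max_{a,b}\{-(X-Z_{ab})^2\}+O(1)$, so is $\varphi$, by \eqref{upper} and \eqref{lower}. The first term of $\varphi$ is a convex function of $X$ with bounded gradient. Writing $h_0$ for the initial metric and using \eqref{proper}, we find
\begin{align*}
\Box\varphi&\ge c\,(\tr_hh_0+\|X\|)-C,\\
\Box|u|^2&\ge2|du|_h^2-C\,(1+\tr_hh_0),\\
\Box\Psi&\ge\sum_ae^{-\ell_a(X)}|d\ell_a(X)|^2_h+2\sum_i|d\ip{\xi_i,X}|_h^2-N .
\end{align*}
In the second line we used that $dd^c\psi(X^0)$ is a fixed smooth basic form.

\smallskip
\emph{Step 4: the bound for $\Theta$.}
By \eqref{omegaX}, $\tr_{\omega_t}\omega_0\le C(1+\tr_hh_0+|du|_h^2)$. Choose $A$ large, then $A'$ larger, and put
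\[
v=\log\Theta+A|u|^2+A'\varphi+\Psi .
\]
Theorem \ref{thm:JS} gives $\Box v\ge\|X\|+\Box\Psi-C$. Consider a point where $\Box v<1$. There $\|X\|\le C$, so $y$ lies in a fixed compact set and the $e^{-\ell_a(X)}$ are bounded below. Since the $n_a$ and $\xi_i$ span $W$, the bound on $\Box\Psi$ gives
\[
\|dX(e)\|^2\le C\,h(e,e)\le C'\,\|dX(e)\|\,\|e\|\qquad(e\in E).
\]
So at this point $dX$ is bounded and $h$ is uniformly positive. By \eqref{torsionpot}, $\Theta$ is bounded there, and hence so is $v$. The maximum principle now bounds $v$, and thus $\Theta$, everywhere.

\smallskip
\emph{Step 5: the limit.}
By Theorem \ref{thm:JS}, $T=\infty$ and the metrics $\omega_t$ satisfy uniform smooth estimates. In the $a$-th chart, $Y$ is determined by $\tilde\psi$, $\ell_a(X)$ and $\ell_{a+1}(X)$. By Step 2, \eqref{omegaX} and \eqref{ell}, these functions are locally bounded with all derivatives. So every sequence $X^{t_i}$ subconverges smoothly to an admissible surface of class $\lambda$.

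Consider the measure $dm=e^{\ip{w,X}}\sqrt{\det h}\,dy=e^{-f}\det h\,dy$. Its total mass is uniformly bounded. With $Z=LX-w$, the first variation formula gives
\[
\frac d{dt}\int_Edm=\int_E\big(\mathrm{div}_mZ^\top-(Z^\perp)^2\big)dm=-\int_E(Z^\perp)^2\,dm\ge0 .
\]
Here the normal spaces are negative definite. The divergence integrates to zero: in the $a$-th sector, its flux density through a line $y^1=\mathrm{const}$ is $e^{-f}(h_{22}\ip{Z,X_1}-h_{12}\ip{Z,X_2})$, which is $O(s_1s_2)$ by \eqref{Z}. The derivative tends to zero along some sequence of times, so $Z^\perp=0$ on a limit surface. As $Z\in W_0$ and $W_0$ contains no spacelike vector, $Z=0$.
\end{proof}

\subsection{Uniqueness}
\begin{proposition}\label{prop:unique}
Two admissible solutions $X,X'$ of $LX=w$ of the same class differ by a translation of $W$.
\end{proposition}
\begin{proof}
Put $\xi=X(y)-X'(y')$ and $\Phi(y,y')=-\xi^2$. We first show that $\Phi$ is bounded above. The numbers $k_{ab}=-\ip{n_a,n_b}$ are non-negative, because $\ell_a(X)>0$ along the ray through $\nu_b$. With $\tau_a=\tau_a(y)$ and $\tau'_b=\tau_b(y')$, we have
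\[
\tfrac12\Phi=\sum_{a,b}k_{ab}\tau_a\tau_b'-\sum_a\tau_a\ell_a(X')-\sum_b\tau'_b\ell_b(X)+O(1).
\]
Since $\ell_a(X')$ is positive and equals $\sum_bk_{ab}\tau_b'+O(1)$, it is at least $\sum_b(k_{ab}\tau'_b-C)_+$. The same holds for $X$. It remains to bound expressions $k\tau\tau'-\tau(k\tau'-C)_+-\tau'(k\tau-C)_+$ with $k>0$ and, say, $\tau'\le\tau$. Such an expression is non-positive if $k\tau'\ge2C$, and is at most $C\tau'\le2C^2/k$ otherwise.

For $y$ in a compact set, $\Phi=-2\sum\tau'_b\ell_b(X)+O(1)$ tends to $-\infty$ as $y'\to\infty$. So $\bar\Phi(y)=\max_{y'}\Phi(y,y')$ is continuous and bounded above.

Orthogonal projection from one spacelike plane of $W$ to another does not decrease lengths. By the singular value decomposition, the tangent planes at $y$ and $y'$ have orthonormal bases $e_i$ and $e'_i$ with $(e_i-e_i')^2\le0$, and equality holds only if $e_i=e'_i$. The Hessian of $\Phi$ for the product metric is the quadratic form
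\begin{equation}\label{hess}
(e,e')\mapsto-2(e-e')^2-2\ip{\xi,\II(e,e)-\II'(e',e')},
\end{equation}
and the traces of the second fundamental forms $\II,\II'$ are the normal parts of $w$. Let $y'$ be a maximizer for $y$. Then $\xi$ is normal to $X'$, and the sum of \eqref{hess} over the pairs $(e_i,e'_i)$ is
\begin{equation}\label{hesssum}
-2\sum_i(e_i-e'_i)^2+2\ip{\xi,w^\top},
\end{equation}
where $w^\top$ is the part of $w$ tangent to $X$. If $\bar\Phi-\chi$ has a local maximum at $y$, then $\nabla\chi=-2\xi^\top$, and $\Delta_h\chi$ is at least \eqref{hesssum}. Since $L=\Delta_h+\nabla_{w^\top}$, we get $L\chi\ge0$. By Lemma \ref{lem:liouville}, $\bar\Phi$ is constant.

Every pair $(y,y')$ with $y'$ a maximizer is therefore a global maximum of $\Phi$. There $\xi$ is normal to both surfaces and \eqref{hess} is negative semidefinite. By \eqref{hesssum}, $e_i=e'_i$, and the vectors $(e_i,e_i)$ lie in the kernel of \eqref{hess}. This gives $\ip{\xi,\II}=\ip{\xi,\II'}=0$. In particular the maximizers are non-degenerate, so they lie locally on finitely many smooth branches $y'(y)$. One of these branches is maximizing on an open set. Along it, $d\xi$ is tangent and $\ip{d\xi,dX}=-\ip{\xi,\II}=0$, so $\xi$ is constant. Both graphs solve an analytic elliptic system, so they differ by $\xi$ everywhere.
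\end{proof}

Part (1) of the Main Theorem now follows. By Propositions \ref{prop:dictionary} and \ref{prop:translator}, the metrics in question, modulo $\T^\C$, correspond to admissible solutions of $LX=w$ modulo $W$. Stability is necessary by Lemma \ref{lem:liouville}. When it holds, Propositions \ref{prop:classes}, \ref{prop:existence} and \ref{prop:unique} show that taking the class is a bijection onto $\cK/W$.

\section{The case $\mathfrak g=\R^2\oplus\su(2)$}\label{sec:su2}
Let $M$ be a compact connected normalized BHE threefold which is not Bismut-flat and has $\mathfrak g\cong\R^2\oplus\su(2)$. The canonical fields generate the central torus $T^2$. So $S=M/T^2$ is a K\"ahler orbifold with an action of $\SU(2)$. The action is non-trivial, since a holomorphic field tangent to $\cV$ lies in $\spn(V_1,V_2)$.

\subsection{The open orbit}
\begin{lemma}\label{lem:3dim}
The group $\SU(2)$ has a three-dimensional orbit in $S$.
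\end{lemma}
\begin{proof}
Otherwise the principal stratum is locally $S^2\times B$, and the isotropy circles rotate only the first factor. The factors are complex and orthogonal. Every closed invariant $2$-form is a constant multiple of the area form of $S^2$ plus a form on $B$. If $A\in\su(2)$ is orthogonal to the isotropy algebra, then $\eta_i(\hat A)=0$ by equivariance, so Lemma \ref{lem:bochner}(b) shows that $f$ is constant. By \eqref{reduced}, $\omega^T=\omega_1+\omega_2$ is a product with constant curvatures $k_1,k_2$, and
\begin{equation}\label{samelson}
k_1+k_2=1,\qquad F_1=\pm\sqrt{k_1k_2}\,(\omega_1-\omega_2),\qquad F_2=-k_1\omega_1-k_2\omega_2 .
\end{equation}
These are the transverse data of the Bismut-flat structures on $S^3\times S^3$ and $S^3\times\R^3$. They determine $M$ locally, which is a contradiction.
\end{proof}

The fields $V_1$ and $\mathfrak{sl}_2(\C)$ therefore span $T^{1,0}M$ outside a proper analytic subset. Its complement $M^o$ is a single orbit of $T^2\times\mathrm{SL}_2(\C)$, on which $T^2$ acts freely. The isotropy group of $S^o=M^o/T^2$ in $\mathrm{SL}_2(\C)$ is one-dimensional. So $S^o$ is covered by $\C^2\setminus\{0\}$ or by the affine quadric $Q=(\PP^1\times\PP^1)\setminus\Delta$, where $\Delta$ is the diagonal.

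Let $\sigma_1,\sigma_2,\sigma_3$ be a left-invariant coframe on $\SU(2)$ with $d\sigma_1=\sigma_2\wedge\sigma_3$ and cyclically, and let $E_j$ be the dual frame. In this section $y$ is a real variable, a prime denotes $d/dy$, and
\[
\tn=\tanh y,\qquad \sh=1/\cosh y,\qquad \tau=\tn^2 .
\]
We parametrize $Q\subset S^2\times S^2$ by $(\tn e_3+\sh e_1,\ \tn e_3-\sh e_1)$, where $y\ge0$ and $(e_j)$ is an oriented orthonormal frame of $\R^3$. The area forms of the factors are $d(\tn\sigma_3\pm\sh\sigma_1)$, and
\[
J\partial_y=E_3,\qquad JE_1=\tn E_2 .
\]
This is the complex structure underlying the triaxial metrics of \cite{DS}. On $\C^2\setminus\{0\}=\R\times\SU(2)$, the same formulas for $J$ hold with $\tn$ replaced by $1$.

In both cases, a closed invariant $2$-form is $d\big(\sum\mu_j(y)\sigma_j\big)$ on the principal orbits, where $\mu$ represents its equivariant moment map. It has type $(1,1)$ exactly when
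\begin{equation}\label{type}
\mu_1'=-\tn\mu_1,\qquad \mu_2'=-\mu_2/\tn .
\end{equation}
The product of two closed invariant forms with moment maps $\mu,\tilde\mu$ is $(\mu\cdot\tilde\mu)'\,dy\wedge\sigma_1\wedge\sigma_2\wedge\sigma_3$. The moment map of $F_i$ is $A\mapsto\eta_i(\hat A)$. The moment maps of $\omega_K,F_1,F_2$ are bounded, since $M$ is compact.

\begin{lemma}
The orbit $S^o$ is covered by $Q$.
\end{lemma}
\begin{proof}
On $\C^2\setminus\{0\}$, bounded solutions of \eqref{type} have $\mu_1=\mu_2=0$. So $\omega_K,F_1,F_2$ and $f$ are invariant under $E_3$. This field generates the scalar rotations, so it is holomorphic and descends to $S^o$. Lift it to $M^o$ by requiring that its value under $\eta_i$ be the coefficient $\mu_3$ of $F_i$. The lift preserves $\eta_1,\eta_2$, so it is holomorphic and Killing. At each point it equals $\hat A$ for a unit vector $A\in\su(2)$. It is thus bounded, and extends to $M$. This gives a third independent central element of $\mathfrak g$, a contradiction.
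\end{proof}

\subsection{The equations}
On $Q$, bounded solutions of \eqref{type} have $\mu_1\in\R\,\sh$ and $\mu_2=0$, and the function $\mu_3$ is odd in $y$. The invariant holomorphic volume form of $Q$ has squared norm proportional to $\sinh2y\,dy\wedge\sigma_1\wedge\sigma_2\wedge\sigma_3$. So $\rho_K$ is $dd^c$ of a function of $y$. We can therefore write
\begin{equation}\label{ansatz}
\omega_K=d(z\tn\sigma_3+\epsilon\sh\sigma_1),\qquad F_1=d(p\tn\sigma_3+c\sh\sigma_1),\qquad F_2=-d(q\tn\sigma_3),
\end{equation}
where $c,\epsilon$ are constants and $z>0,p,q$ are smooth functions of $\tau\in[0,1)$. Put $\Pi=\tau(z^2-\epsilon^2)$. Then $\omega_K^2=\Pi'\,dy\wedge\sigma_1\wedge\sigma_2\wedge\sigma_3$, and the equation $F_2=-\rho_K$ reads
\begin{equation}\label{ricci}
\tn q=\coth2y-\tfrac12(\log\Pi')' .
\end{equation}
We add a constant to $f$ so that $z(0)=1$. Positivity of $\omega_K$ at $\tau=0$ then means $|\epsilon|<1$.

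By Lemma \ref{lem:bochner}(b), the metric induced on the $\SU(2)$-orbits in $M$ is a fixed multiple of $\sum\sigma_j^2$. Its entries in the frame $(E_j)$ include
\[
g_{11}=e^fz\tau+c^2\sh^2,\quad g_{22}=e^fz,\quad g_{13}=\sh\tn(cp-\epsilon e^f),\quad g_{33}=e^f(z\tn)'+\tau(p^2+q^2).
\]
The first two show that the multiple is $c^2$, so $c\neq0$. The only non-trivial equivariant automorphism of $Q$ exchanges the two factors, and it changes the sign of $c$. Hence $S^o=Q$, and we may assume $c>0$. The entries $g_{22}$ and $g_{13}$ give
\begin{equation}\label{alg}
e^f=c^2/z,\qquad p=c\epsilon/z .
\end{equation}
The equations $g_{33}=c^2$ and $\Lambda F_2=-1$ become
\begin{equation}\label{ode}
2c^2(1-\tau)\frac{dz}{d\tau}=z(c^2-p^2-q^2),\qquad 2\frac d{d\tau}\big(\tau z(c^2-q)\big)=c^2\Big(z+\frac{\epsilon^2}z\Big).
\end{equation}

Put $R=c^2-p^2-\tau q^2$. A direct computation from \eqref{alg} and \eqref{ode} gives
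\begin{equation}\label{ids}
\frac{z'}z=\frac{\tn(R-\sh^2q^2)}{c^2},\qquad \Pi'=\frac{2\tn z^2R}{c^2},\qquad(\tau zq)'=\tn zR,\qquad (z^2R)'=2\tn(1-q)z^2R .
\end{equation}
Conversely, \eqref{alg} and \eqref{ode} imply all of \eqref{reduced} as long as $R>0$. Indeed, \eqref{ricci} follows from the second and fourth identities in \eqref{ids}. The form $F_1$ is primitive because $\tau zp+\epsilon c\sh^2$ is constant. Pluriclosedness follows by differentiating $z\tn(e^f)'=\tau(p^2+q^2)+c^2\sh^2-c^2$.

\subsection{Analysis of the equations}
\begin{proposition}\label{prop:ode}
For $c>0$ and $|\epsilon|<1$, the system \eqref{alg}, \eqref{ode} has a unique smooth solution on $[0,1)$ with $z(0)=1$. It satisfies $z,q,R>0$.

If $c>1$, then $z$ has a positive finite limit at $\tau=1$, and $(p,q)$ has a limit $(p_\infty,q_\infty)$. The map $\epsilon\mapsto(p_\infty,q_\infty)$ is a bijection from $(-1,1)$ onto the arc
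\begin{equation}\label{arc}
p_\infty^2+q_\infty^2=c^2,\qquad q_\infty>\frac{2c^2}{1+c^2}.
\end{equation}
\end{proposition}
\begin{proof}
For solutions which are continuous at $\tau=0$, the second equation of \eqref{ode} is equivalent to
\begin{equation}\label{average}
z(c^2-q)=\frac{c^2}2\int_0^1\Big(z+\frac{\epsilon^2}z\Big)(\theta\tau)\,d\theta .
\end{equation}
Substitute this into the first equation. Picard iteration gives a unique local solution, which is analytic and depends continuously on $\epsilon\in[-1,1]$.

Let $|\epsilon|<1$. Then $R(0)=c^2(1-\epsilon^2)>0$, and \eqref{ids} shows that $R>0$ and $q>0$ as long as the solution exists. So $p^2+\tau q^2<c^2$, and $z'/z$ is bounded away from $y=0$. Hence the solution is global. Also $z'\le\tn z$, so $z\le(1-\tau)^{-1/2}$, and $|p|<c$ gives $\epsilon^2/z\le z$. Thus \eqref{average} has a positive finite limit at $\tau=1$.

Let $c>1$. Since $\limsup q\le c<c^2$, the function $z$ is bounded. The increasing function $\tau zq$ then converges, and by \eqref{average} so do $z,q,p$, with $\lim z>0$. By the third identity in \eqref{ids}, $R$ is integrable in $y$, so $p_\infty^2+q_\infty^2=c^2$. By the fourth, $q_\infty\ge1$.

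For $\epsilon=0$ the limit is $(0,c)$, and changing the sign of $\epsilon$ only changes the sign of $p$. So let $0<\epsilon<1$, and put
\[
u=\frac z\epsilon=\frac cp>1,\qquad v=\frac{c^2-q}{cp}<u .
\]
The system becomes
\[
v(\tau)=\frac1{2\tau}\int_0^\tau\Big(u+\frac1u\Big),\qquad 2(1-\tau)\frac{du}{d\tau}=u-\frac1u-\frac{c^2(u-v)^2}u,\qquad u(0)=\frac1\epsilon .
\]
Compare two solutions with $u_1(0)>u_2(0)$. At a first point where $u_1=u_2$ we would have $v_1>v_2$, and hence $du_1/d\tau>du_2/d\tau$. This is impossible, so $u_1>u_2$ throughout.

It follows that $v(1)$ is strictly decreasing in $\epsilon$. It is continuous by dominated convergence, and it tends to $\infty$ as $\epsilon\to0$. It tends to $1$ as $\epsilon\to1$, because $u=v=1$ is the solution for $\epsilon=1$. Finally,
\[
v(1)=\frac{c^2-q_\infty}{c\sqrt{c^2-q_\infty^2}} .
\]
The right-hand side increases strictly to $\infty$ for $q_\infty\in[1,c)$, and equals $1$ at $q_\infty=2c^2/(1+c^2)$.
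\end{proof}

\subsection{Extension across the diagonal}
Let $S_k$ be $\PP^1\times\PP^1$ with orbifold group $\Z_k$ along $\Delta$. Near $\Delta$, the function $\varsigma=\sh^{2/k}$ is a smooth positive multiple of the squared modulus of a uniformizing coordinate. The form $\omega_K^2$ extends to a volume form on $S_k$ exactly when $\Pi'/\varsigma$ extends smoothly and positively. By \eqref{ricci}, this forces $q\to1+1/k$.

\begin{lemma}\label{lem:extend}
If $c>1$ and $q_\infty=1+1/k$, then $\omega_K,F_1,F_2$ and $f$ extend to a smooth solution of \eqref{reduced} on $S_k$.
\end{lemma}
\begin{proof}
Put $\tilde R=R/\varsigma$. Since $\tau=1-\varsigma^k$, the identities \eqref{ids} give
\[
\frac{dz}{d\varsigma}=-\frac{kz}{2c^2}(\tilde R-\varsigma^{k-1}q^2),\qquad \frac{d(\tau zq)}{d\varsigma}=-\frac k2z\tilde R,\qquad \frac{d\log(z^2\tilde R)}{d\varsigma}=k\,\frac{q-q_\infty}\varsigma .
\]
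The third equation gives $\tilde R=O(\varsigma^{-1/2})$, and the first two then give $q-q_\infty=O(\varsigma^{1/2})$. So $\tilde R$ is continuous and positive at $\varsigma=0$. If $\tilde R$ is of class $C^j$, then $z$ and $q$ are of class $C^{j+1}$, and by the third equation so is $\tilde R$. Hence $z,p,q,\tilde R$ are smooth in $\varsigma$.

The forms $d(\tn\sigma_3)$ and $d(\sh\sigma_1)$ are smooth on $S_k$, and so is $\varsigma\tn\sigma_3=-\frac k2d^c\varsigma$. Therefore the forms \eqref{ansatz} are smooth. The form $\omega_K$ is positive along $\Delta$ because $\tilde R>0$.
\end{proof}

\begin{proof}[Proof of parts $(2)$ and $(3)$ of the Main Theorem]
Put $q_\infty=1+1/k$, $p_\infty=b$ and $c^2=b^2+q_\infty^2$. For $k\ge2$, condition \eqref{arc} reads $c^2<(k+1)/(k-1)$, which is \eqref{range}. In this range, Proposition \ref{prop:ode} and Lemma \ref{lem:extend} give exactly one solution \eqref{ansatz} on $S_k$. The classes $[F_1],[F_2]$ are linearly independent, since $c\ne0$.

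Regard $S^3$ as the unit sphere in $\C^2$, and let
\[
\Sigma_k=\{(\mathbf z,\mathbf w,\zeta)\in S^3\times S^3\times\C:\ \det(\mathbf z,\mathbf w)=\zeta^k\}.
\]
Using the action of $\SU(2)$ to fix $\mathbf z$, we see that $\Sigma_k\cong\SU(2)\times\{|w_1|^2+|\zeta|^{2k}=1\}\cong S^3\times S^3$. The action $(t_1\mathbf z,\,t_1^{-1}t_2^k\mathbf w,\,t_2\zeta)$ makes $\Sigma_k$ a principal $T^2$-orbibundle over $S_k$. As $\Sigma_k$ is $2$-connected, the orbifold $S_k$ is simply connected, and the two Chern classes form a basis of $H^2_{\rm orb}(S_k,\Z)$.

So there are a basis $V_1,V_2$ of the Lie algebra of $T^2$ and an $\SU(2)$-invariant connection $\eta_1V_1+\eta_2V_2$ with curvature $F_1V_1+F_2V_2$. Define $J_{k,b}$ by horizontal lift and $JV_1=V_2$, and put $g_{k,b}=\eta_1^2+\eta_2^2+e^fg_K$. By Section \ref{sec:sym}, this is a normalized BHE structure.

For $k\ge2$, the identity component of the automorphism group of $S_k$ is $\mathrm{PSL}_2(\C)$. Hence $\mathfrak g\cong\R^2\oplus\su(2)$. The structure is not Bismut-flat, since it would then be homogeneous \cite{WYZ}. The orbifold order $k$ and the number $b=\frac1{4\pi}\int_\Delta F_1$ are invariants. This proves (2).

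For (3), by Proposition \ref{prop:dichotomy} and Section \ref{sub:lift} it remains to identify the manifold $M$ considered in this section. The set $S\setminus Q$ is a single $\SU(2)$-orbit, and it is analytic. It is not a point, since the holomorphic functions on $Q$ would then extend to $S$. So it is a rational curve, and $S$ is smooth as a complex surface.

The isotropy algebras define an equivariant meromorphic map $S\to\PP(\mathfrak{sl}_2(\C))$. It is holomorphic because there are no fixed points, and it is a double cover branched over the conic. Thus $S=S_k$ for some $k\ge1$. We have seen that $q\to1+1/k$, so $R>0$ gives $c>1$, and Proposition \ref{prop:ode} applies. Put $b=p_\infty$.

If $k=1$, the constant solution $z=1$, $p=b$, $q=2$ has the required limits, so it is our solution. It is of the form \eqref{samelson}, which is excluded. Hence $k\ge2$, condition \eqref{range} holds, and the transverse data are those of $g_{k,b}$. The bundle $M\to S_k$ is associated with $\Sigma_k$ by a homomorphism $T^2\to T^2$, whose kernel is finite because $[F_1],[F_2]$ are independent. Since $S_k$ is simply connected, the curvature determines the connection up to gauge. This proves (3).
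\end{proof}

\begin{remark}\label{rem:noncompact}
For $0<c\le1$ and $|\epsilon|<1$, Proposition \ref{prop:ode} gives complete non-Bismut-flat BHE structures on $S^3\times S^1\times\R^2$, viewed as a $T^2$-bundle over $Q$. Indeed, $\tn q<1$, so \eqref{ids} shows that $z^2R$ has a positive lower bound. If $\int R\,dy$ were finite, $z$ would be bounded and $R$ would be bounded below, a contradiction. So $\int R\,dy=\infty$ and $z\to\infty$. Since $|dy|_g^2=1/R$ and $R\le1$, the metric is complete. Finally, $|\vartheta|^2=1+|df|^2$ is not constant, since $df$ vanishes at $y=0$ but not identically. Bismut-flat metrics have parallel torsion \cite{WYZ}, so the metric is not Bismut-flat.
\end{remark}

\section{Examples and comparison with other compact BHE threefolds}\label{sec:ex}
The number $N$ counts the two-dimensional $\T$-orbits. It equals $4$ for the compact examples of \cite{PR} and \cite{ALL}. When $N=4$, condition \eqref{stable} forces $\ip{n_1,n_3}<0$ and $\ip{n_2,n_4}<0$. So the $n_a$ are independent and $\cK/W$ is a point. Those metrics are thus determined by their toric data, up to $\T^\C$.

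We now prove Theorem A. The map $\mathcal X\to M_\cD$ is a principal $\C$-bundle. Hence $\pi_1(M_\cD)=\Gamma/\sum\Z v_a$, and $c_1(M_\cD)=0$ if some integral linear form equals $1$ on all $v_a$. By results of Oh \cite{Oh1,Oh2}, a closed simply connected spin $6$-manifold with an effective $T^4$-action whose orbit space has $N\geq4$ edges is $M_{N-3}$. The corresponding $5$-manifold with a $T^3$-action is $\#(N-3)(S^2\times S^3)$. In particular, if $\cD$ is stable and the $v_a$ generate $\Gamma$, then $M_\cD\cong M_{N-3}$.

\subsection{Examples with arbitrary second Betti number}
Take $A,B>0$ with $2/A+2/B=1$. In $W=\R^{2,4}$ choose $n_1,\dots,n_4$ whose only non-zero products are $\ip{n_1,n_3}=-A$ and $\ip{n_2,n_4}=-B$. The vector $w=(n_1+n_3)/A+(n_2+n_4)/B$ satisfies \eqref{stable}, and $w^2=-1$.

Let $E^*\subset w^\perp$ be a null plane which meets each $\spn(n_a,n_{a+1})$ trivially. Put $W_0=(E^*)^\perp$, $\mathfrak t=W/E^*$ and $\mathfrak v=W_0/E^*$. Let $v_a$ be the class of $n_a$, and complete $V_2=-[w]$ to an orthonormal basis of $\mathfrak v$.

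The $\nu_a$ form a complete fan. Indeed, consecutive ones are independent, since null vectors of $W_0$ lie in $E^*$. Also $\nu_{a-1}$ and $\nu_{a+1}$ lie on opposite sides of $\R\nu_a$: otherwise $W_0$ would contain a vector $n_{a+1}-\alpha n_{a-1}-\alpha'n_a$ with $\alpha>0$, and such a vector is spacelike. Finally, four turns of angle less than $\pi$ can wind only once.

Given $k\ge1$, put $e=(v_2-v_1)/k$ and insert the vectors $v_1+je$, $0<j<k$. We lift them to the segment from $n_1$ to $n_2$. The result is a null lift with $N=k+3$ which satisfies \eqref{stable}. We use two choices of $E^*$.

\begin{enumerate}[$\bullet$]
\item Choose $E^*$ with $E^*\cap\spn(n_1,\dots,n_4)=0$, and let $\Gamma$ have basis $v_1,e,v_3,v_4$. This is a stable toric datum, and $M_\cD\cong M_k$.
\item Take $B=(2k+1)A$, and choose $E^*$ containing the null vector $n_2+kn_3+kn_4-(2k+1)n_1\in w^\perp$. This vector spans $E^*\cap\spn(n_1,\dots,n_4)$, because $w^\perp\cap\spn(n_1,\dots,n_4)$ has signature $(2,1)$. With $e'=v_3-v_1$ we get $v_4=v_1-e-e'$. Let $\Gamma$ have a basis consisting of $v_1,e,e'$ and any fourth vector. This is a stable toric datum with $c_1=0$ and $\pi_1=\Z$, generated by an orbit of the fourth circle. An invariant closed $1$-form generating $H^1(M_\cD,\Z)$ gives an equivariant map to that circle. So $M_\cD$ is the product of $S^1$ and a simply connected spin $5$-manifold with a $T^3$-action, that is, $M_\cD\cong S^1\times\#k(S^2\times S^3)$.
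\end{enumerate}

This proves the first statement of Theorem A. Transversally, these examples are partial resolutions of $A_{k-1}$-singularities. That such resolutions might give new solutions was suggested in \cite{ALLR}.

\subsection{Regular examples}
The Calabi-Eckmann structure on $M_1=S^3\times S^3$ is regular. For $3\le k\le8$, put $N=k+3$. We choose a smooth complete fan with $N$ rays, together with an involution $\iota$.

\begin{enumerate}[$\bullet$]
\item If $N$ is even, take any centrally symmetric smooth fan, and $\iota=-\mathrm{Id}$. Let $\nu_r$ be any of its rays.
\item If $N=2r+1$, with $r=3,4,5$, use the lattice $\{y\in\Z^2:y^1\equiv y^2\bmod2\}$. Put $\nu_{\pm a}=(2-a,\pm a)$ for $0\le a<r$ and $\nu_{\pm r}=(-1,\pm1)$. Let $\iota$ be the reflection in the first axis.
\end{enumerate}

Let $h_a$ equal $1$ on $\nu_r$, $-1$ on $\iota\nu_r$, and $0$ on the other rays. Put $p_a=(sh_a,-1)$ with $s>0$, and let $\Gamma$ be generated by the $v_a=(\nu_a,p_a)$. This is a lattice of rank four which projects onto the lattice of the fan. We obtain a toric datum for which $V_1,V_2$ generate a free $T^2$-action. The quotient is the toric surface $S$ of the fan.

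Let $D=\sum h_aD_a$, where the $D_a$ are the toric divisors. For the lattice area form, $q_a=p_{a-1}+p_{a+1}+(D_a^2)\,p_a$. Therefore
\[
\sum_ap_a\cdot q_a=K_S^2+s^2D^2=12-N+s^2D^2 .
\]
The class of $D$ is non-zero, and it is orthogonal to $K_S$ because it is odd under $\iota$. As $K_S^2>0$, the Hodge index theorem gives $D^2<0$. By Lemma \ref{lem:lift}, there is a null lift for a suitable $s$. Averaging, we make it equivariant for the isometry $(y,x,\psi_1,\psi_2)\mapsto(\iota y,\iota^*x,-\psi_1,\psi_2)$. The vector $w=(0,0,(0,-1))$ satisfies $\ip{w,n_a}=-1$.

If $N$ is even, then $\sum n_a=Nw$, so the datum is stable. If $N$ is odd, we look for coefficients with $m_a=m_{-a}$. It suffices that $0$ be interior to the convex hull of the pairs $(\nu_a^1,\mu_a^1)$ of first coordinates. The equations of a null lift give successively
\[
\mu_0=(\tfrac14,0),\qquad \mu_1=(\tfrac38,\tfrac18),\qquad \mu_2=(\tfrac12,\tfrac14),
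\]
and $(n_r+n_{-r})^2=0$ gives $\mu_r^1=-\frac12$. The pairs for $a=0,2,r$ span $\R^2$ and satisfy
\[
(2,\tfrac14)+\tfrac32(0,\tfrac12)+2(-1,-\tfrac12)=0 .
\]
So the datum is again stable. By the Main Theorem, $M_k$ has a regular BHE structure for $3\le k\le8$.

It remains to exclude the other values, for which known obstructions suffice. Suppose that $M_k$ has a regular structure. The quotient $S$ is simply connected, with $b_2(S)=k+1$ and positive scalar curvature, so it is rational. The class $[F_1]$ is primitive, and it is non-zero because $b_1(M_k)=0$. Integrating \eqref{reduced} gives $9-k=c_1(S)^2=-[F_1/2\pi]^2>0$. Thus $k\le8$.

If $k=2$, then $S$ is a Hirzebruch surface blown up at one point. The group $\mathrm{Aut}^o(S)$ is the identity component of the stabilizer of that point, so it has dimension at least four. By \cite[Corollary 1.3]{ALL} it is reductive, so it acts faithfully on the tangent plane at the point. It also preserves the direction of the fibre, and is therefore a torus of dimension at most two. This contradiction completes the proof of Theorem A.

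\end{document}
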